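\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\disk}{\mathbb{D}^2}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\lng}{length}

\begin{document}
\title{Logarithmically bi-Lipschitz structures on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a proper, locally Ahlfors $2$-regular, locally linearly locally contractible metric surface has charts that are bi-Lipschitz up to a fixed power of the logarithm of the scale. If this estimate is required only on a finite range of scales, the charts can be taken quasisymmetric. As an application, we show that the worst distortion needed to map such a surface into the plane, between scales of ratio $N$, lies between $(\log N)^{3/2-\ep}$ and a multiple of $(\log N)^{10}$.
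\end{abstract}

\section{Introduction}

The uniformization problem for a metric surface asks how faithfully its distances can be represented in the plane. Bonk and Kleiner \cite{BK} proved that an Ahlfors $2$-regular, linearly locally contractible sphere is quasisymmetric to the round one. Wildrick \cite{Wi} localized this: a proper surface that is locally Ahlfors $2$-regular and locally linearly locally contractible ($LLLC$) is covered by quasisymmetric disks. The definitions are recalled in Section \ref{defs}. Later work has treated higher topology \cite{GW,Ik,FM}, produced canonical parameterizations \cite{Ra,LW}, and obtained weaker parameterizations under much weaker hypotheses; see the survey \cite{Nt}.

As far as distances are concerned, these theorems give bi-H\"older charts whose exponents depend on the surface. Heinonen and Semmes asked whether the conclusion for spheres could be bi-Lipschitz equivalence; see \cite[Question 4]{DPT}. Laakso \cite{La} showed that it cannot, and Bishop \cite{Bi} found a surface in $\reals^3$ with the same defect.

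We show that the failure is never more than logarithmic.

\begin{theorem}\label{main}
Let $(X,d)$ be a proper, locally Ahlfors $2$-regular, $LLLC$ metric surface. For every point of $X$ there are a neighborhood $\Omega$, a homeomorphism $f\colon\Omega\to\disk$ and a constant $C$ such that, for distinct $x,y\in\Omega$ and $r=d(x,y)$,
$$\frac{r}{C\log^{10}(2+1/r)}\leq |f(x)-f(y)|\leq C\,r\log^{10}(2+1/r).$$
\end{theorem}

The full statement is Theorem \ref{existence}. It is quantitative, and it contains Wildrick's theorem, which is also the starting point of its proof. In particular, it provides quasisymmetric charts that satisfy the estimate down to any prescribed scale. Their distortion functions grow logarithmically with that scale, and they cannot stay bounded (Remark \ref{noqs}).

A power of the logarithm is the right order of loss. Laakso's example suggests that the best power should be $1/2$. We show in Section \ref{app} that it is at least $3/2$. We do not determine the best power, and we do not expect $10$ to be sharp.

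The proof builds the two coordinates of $f$ in turn, on a fine triangulation. We first construct a Lipschitz function $u$ that can be increased and decreased at a definite rate from every point. This step loses no logarithm. At each scale we freeze the edges on which an optimal Lipschitz extension is steep, and we make the remaining regions steep by inserting interlocking trees at different heights. Next we add to $u$ a small random function at every scale, so that neighboring bands between level curves have almost equal areas. The second coordinate is then defined by measuring area along the bands.

Several ideas are borrowed. Rajala \cite{Ra} also obtains one coordinate from the level sets of the other. Lexicographically minimal extensions are a standard tool; see \cite{SS}. Random multiscale Lipschitz functions are used to spread mass in work on graph bandwidth \cite{Fe}, and averaging over shifted dyadic grids goes back to \cite{GJ}.

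\section{Application to bi-Lipschitz distortion}\label{app}

Let $B$ be a closed ball of radius $R$ in a metric space, and let $N\geq2$. Denote by $D(B,N)$ the infimum of the numbers $D$ for which some map $f\colon B\to\reals^2$, not necessarily continuous, satisfies
$$d(x,y)/D\leq|f(x)-f(y)|\leq d(x,y)\quad\text{whenever } d(x,y)\geq R/N.$$
For maps of doubling spaces into Hilbert space, the worst order of the corresponding quantity is $\sqrt{\log N}$; see \cite{GKL}. The plane behaves differently.

\begin{theorem}\label{distortion}
\begin{itemize}
\item[(i)] In the setting of Theorem \ref{wildrick}, there is $C=C(C_K,\Lambda_K)$ such that $D(\bar B(z,R),N)\leq C\log^{10}N$ for all $R\leq R_0/C$.
\item[(ii)] Let $\beta<3/2$. There are geodesic two-spheres $\Sigma_i$, Ahlfors $2$-regular and linearly locally contractible with constants depending only on $\beta$, closed balls $B_i\subset\Sigma_i$ of radius $o(\diam\Sigma_i)$, and numbers $N_i\to\infty$, such that $D(B_i,N_i)\geq(\log N_i)^\beta$.
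\end{itemize}
\end{theorem}

Part (i) is proved in Section \ref{end}. Part (ii) combines the iteration of Laakso and Lang--Plaut \cite{La,LP} with a packing argument in the target, in the spirit of \cite{BGN}.

\begin{proof}[Proof of (ii)]
Choose an integer $\ell\geq2$ so that $b=\ell^2-1$ and $q=\log b/\log\ell\in(1,2)$ satisfy $q-1/2>\beta$. Constants in this proof depend only on $\ell$.

Let $H_0$ be a path of three edges, with its endpoints as terminals. To form $H_j$, join $b$ copies of $H_{j-1}$ in parallel and attach a path of $\ell^j$ edges at each end. Fix a large $J$, put $H=H_J$, and let $m\asymp\ell^J$ be the distance between its terminals. There are $b^J\asymp m^q$ central edges in $H$, at mutual distance at least $2$.

Let $G_0$ be an edge, and obtain $G_{k+1}$ from $G_k$ by replacing every edge with a copy of $H$. Edges have length $1$. Let $G$ consist of two copies of $G_{k+1}$ in parallel, drawn in the plane. The \emph{height} of a point is its distance from the first terminal. Every point lies on a geodesic between the terminals. Every face is bounded by two paths of increasing height, whose common length we call its \emph{size}. Let $\Sigma$ be obtained by gluing a round hemisphere into every face, including the outer one. It contains $G$ isometrically.

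We check the geometry of $\Sigma$. Degrees are bounded, so it suffices to treat radii $r\geq1$. As $b>\ell$, the graph $H_j$ is covered by $Cb^{j-i}$ balls of radius $\ell^i$. It follows that an $r$-ball in $H$ is covered by $C(r/s)^q$ balls of radius $s$. In $G$ we lose the factor $C$ once for each generation between $s$ and $r$. For large $m$ this gives the bound $C(r/s)^{q'}$, where $q'=1+q/2<2$.

By planarity, a path in $G$ from the left of a face to its right must reach the height of the top or the bottom of that face. Hence each hemisphere is isometrically embedded. On a face of size at least $s$, mark a point of each side whose height is a multiple of $s/4$ and is at least $s/4$ from both ends. The left marks of different faces are $s/4$-separated, as are the right marks. So an $r$-ball meets at most $C$ faces of size at least $r$, and at most $C(r/s)^{q'}$ faces of size between $s$ and $2s\leq 2r$. Summing over dyadic $s$ shows that its area is at most $Cr^2$. For the lower bound, every point of $G$ lies in a two-terminal piece of any prescribed diameter, up to a bounded factor, and the faces beside that piece are at least as large.

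An $r$-ball that misses $G$ is a disk. Consider one that meets $G$, with $r\leq c\diam\Sigma$. Push it radially out of the hemispheres of size greater than $100r$. It lands in a connected subcomplex $Z$ of diameter at most $Cr$. Fill in every complementary component of $Z$ except the one containing the outer face. The result is contractible. Its diameter is at most $Cr$, since from any enclosed point of $G$ both increasing and decreasing paths must reach $Z$. Thus $\Sigma$ is linearly locally contractible.

Now take $k=3\lceil100m\log m\rceil$ and $N=m^k$. The closed ball $B$ of radius $N$ about a terminal contains a copy of $G_k$. Let $f$ and $D$ be as in the definition of $D(B,N)$. We claim that $D\geq cm^{q-1/2}$, and we may assume $D\leq m^2/2$.

Let $\lambda_j$ be the largest factor by which $f$ stretches the pair of endpoints of an edge of generation $j$ in this copy. Then $1/D\leq\lambda_0\leq\dots\leq\lambda_k\leq1$. By the choice of $k$, some $j$ satisfies $\lambda_{j+3}\leq(1+\frac1{10m})\lambda_j$. Take an edge realizing $\lambda_j$, and rescale so that the copy of $H$ replacing it has unit edges. After dividing $f$ by $\lambda_j$ and applying an isometry, its terminals map to $(0,0)$ and $(m,0)$.

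A vertex of generation $j+3$ at height $t$ in this copy is mapped within $(1+\frac1{10m})t$ of the first point, and within $(1+\frac1{10m})(m-t)$ of the second. So its image $(\xi,\zeta)$ has $|\xi-t|\leq1/10$ and $|\zeta|\leq\sqrt m$. Along an increasing chain of such vertices, $\xi$ moves in steps of at most $2/m^2$. Hence each central edge contains a vertex with $|\xi-m/2|\leq1/m^2$. The images of these $b^J$ vertices are $2/D$-separated, so their second coordinates are $1/D$-separated. Thus $b^J-1\leq2D\sqrt m$, which is the claim. Since $\log N\leq Cm\log^2m$, letting $J\to\infty$ finishes the proof.
\end{proof}

\begin{remark}\label{noqs}
Fix $m$ and let $k\to\infty$. In each copy of $H$ there are two vertices at middle height whose distance is comparable to that of the terminals. An $\eta$-quasisymmetric map preserves this property, so $\lambda_{j+1}\geq(1+c(\eta))\lambda_j$. Its distortion is therefore at least a power of $N$. Consequently the distortion function in Theorem \ref{existence}(iii) must depend on $N$.
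\end{remark}

\section{Notation, definitions and preliminary results}\label{defs}

\subsection{Metric surfaces}

A metric space $X$ is \emph{locally Ahlfors $2$-regular} and $LLLC$ if to each compact $K\subset X$ one can assign $R_K>0$ and $C_K,\Lambda_K\geq1$ with the following two properties. For $x\in K$ and $0<r\leq R_K$, we have $r^2/C_K\leq\mathcal H^2(\bar B(x,r))\leq C_Kr^2$, and $B(x,r)$ contracts inside $B(x,\Lambda_Kr)$. An embedding $f$ is \emph{$\eta$-quasisymmetric}, where $\eta$ is a homeomorphism of $[0,\infty)$, if $d(x,y)\leq t\,d(x,w)$ implies $d(fx,fy)\leq\eta(t)\,d(fx,fw)$. We use the elementary properties of such maps from \cite[Chapter 10]{He}.

\begin{theorem}[Wildrick {\cite[Theorem 4.1]{Wi}}]\label{wildrick}
Let $X$ be a proper, locally Ahlfors $2$-regular, $LLLC$ surface. Suppose that $K$ is compact, $\bar B(z,R_0)\subset K$ and $0<R_0\leq R_K$. There are $A_1,A_2,\eta$, depending only on $C_K$ and $\Lambda_K$, such that for each $0<R\leq R_0/A_1$ some neighborhood $\Omega$ with $B(z,R/A_2)\subset\Omega\subset B(z,A_2R)$ is $\eta$-quasisymmetric to $\disk$.
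\end{theorem}

Fix this setting and the radius $R$, enlarging $A_1$ if necessary. We call $C_K,\Lambda_K$ \emph{the data}. The letters $c,C$ and the symbol $\asymp$ refer to positive constants depending only on the data.

The point $z$ corresponds to a point of $\disk$ at distance at least $c$ from $\partial\disk$. Otherwise a short segment running from it to $\partial\disk$ would correspond to a subset of the compact ball $\bar B(z,R/2A_2)\subset\Omega$. We may therefore identify a closed Euclidean square $Q$ of side $c$, centered at $z$, with a set between $B(z,cR)$ and $B(z,R/2A_2)$.

On $Q$ the metric $\rho=d/R$ is quasisymmetric to the Euclidean one. It is Ahlfors $2$-regular, because each ball of $Q$ contains a ball of $X$ of comparable radius. Quasisymmetric maps between Ahlfors $2$-regular spaces preserve the Loewner property \cite{Ty}, and regular Loewner spaces are quasiconvex \cite[Theorem 3.13]{HK}. Both statements are quantitative. So any $x,y\in Q$ are joined in $Q$ by a curve of $\rho$-length at most $C\rho(x,y)$.

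\subsection{Polyhedral models}

For small $t>0$, partition $Q$ into the maximal dyadic squares of $\rho$-diameter at most $t$. By quasisymmetry, their $\rho$-diameters are comparable to $t$, and squares that touch have comparable Euclidean sides. Joining the center of each square to all vertices on its boundary gives a triangulation $\T(t)$. Up to Euclidean similarity it has only a bounded number of local patterns. Disjoint simplices of $\T(t)$, or of its second barycentric subdivision, are $ct$-separated.

Let $N=2^n$ be large and put $\T=\T(1/N)$. Let $Y$ be $Q$ with the path metric $d_N$ that makes each triangle of $\T$ equilateral of side $1$. If $\ell(x)$ is the Euclidean diameter of a triangle containing $x$, then
\begin{equation}\label{model}
d_N(x,y)\asymp\begin{cases}|x-y|/\ell(x)&\text{if }|x-y|\leq\ell(x),\\ N\rho(x,y)&\text{otherwise.}\end{cases}
\end{equation}
In the second case, one inequality follows by adding the diameters of a chain of triangles. The other follows by cutting a curve of $\rho$-length at most $C\rho(x,y)$ into pieces of length $c/N$. Hence $Y$ is Ahlfors $2$-regular and quasisymmetric to $(Q,\rho)$, uniformly in $N$.

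Until Section \ref{end}, all metric notions refer to $Y$. Distances between vertices are measured along edges, which changes them by a bounded factor. By quasisymmetry, taking the Euclidean convex hull increases diameters by a bounded factor. So curves that are uniformly within $r$ of each other are homotopic with tracks of diameter at most $Cr$.

For $C\leq h\leq cN$, write $\T_h=\T(h/N)$, and let $\T_h''$ be its second barycentric subdivision. Their edges have diameter comparable to $h$. A Euclidean segment of diameter at most $Ch$ can be cut into $C(\ep)$ pieces of diameter at most $\ep h$. Replacing the pieces by shortest paths gives a curve of length at most $C(\ep)h$ within $O(\ep h)$ of the segment. We call this \emph{straightening}.

The next lemma is a discrete form of Wildrick's construction of chord-arc loops.

\begin{lemma}\label{cycle}
There is a simple cycle $\Gamma$ in $\T$, bounding a closed disk $\Delta\supset B(z,2c_1N)$ with $c_1\asymp1$, such that any two of its vertices at distance $r$ are joined by a subarc of length at most $Cr$.
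\end{lemma}

\begin{proof}
Minimize $\int(1+N^2/\dist(\cdot,z)^2)\,ds$ over closed edge paths that miss $z$ and wind around it. A straightened square about $z$ shows that the minimum is at most $CN$. Let $\Gamma$ be a minimizer and $s=\dist(z,\Gamma)$. Its convex hull contains $z$, so $\diam\Gamma\geq cs$. The integral is then at least $cN^2/s$, whence $s\geq cN$.

Thus the weight is bounded within $s/2$ of $\Gamma$. A shortest path between vertices of $\Gamma$ at distance $r\leq s/2$ splits $\Gamma$ into two loops, one of which winds around $z$. By minimality the discarded arc has length at most $Cr$. In particular $\Gamma$ is simple. For $r>s/2$, use $\lng\Gamma\leq CN$.
\end{proof}

\subsection{Bipolar functions}\label{bip}

Fix vertices $p_-,p_+$ that divide $\Gamma$ into arcs whose lengths differ by at most $1$. Functions on the vertices of $\Delta$ are extended affinely to triangles. The \emph{increment} of an edge is the absolute difference of the values at its ends.

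Let $S$ be a subgraph with $\Gamma\subset S\subset\Delta$. A function is \emph{bipolar on $S$} if no edge of $S$ has increment zero, every vertex of $S$ other than $p_+$ has a higher neighbor in $S$, and every vertex other than $p_-$ has a lower one. Two standard facts then hold \cite{FOR}. First, each face of $S$ in $\Delta$ is a Jordan domain bounded by two increasing paths, its \emph{sides}. Second, the ascending edges at each vertex are consecutive.

\begin{lemma}\label{lex}
Prescribe values on a set $Z$ of vertices containing those of $S$. For finitely many paths $x_0,\dots,x_l$ with ends in $Z$, each given a sign, also require $\pm(w(x_i)-w(x_0))\geq i$ for all $i$. Suppose that some function meets these requirements and has increments at most $P'$ outside $S$. Then there is such a function $w$ with the following property. Each vertex outside $Z$ that meets an edge of increment at least $1$ has a neighbor higher by at least $1$ and a neighbor lower by at least $1$.
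\end{lemma}

\begin{proof}
List the increments outside $S$ in decreasing order, and choose $w$ to minimize this list lexicographically. Suppose that $x\notin Z$ has a neighbor higher by at least $1$, but none lower by at least $1$. Raising $w(x)$ slightly would improve the list. So $x=x_i$ on a negative path, and $w(x_i)=w(x_0)-i$. But then $w(x_{i+1})\leq w(x)-1$, a contradiction. The other case is symmetric.
\end{proof}

\subsection{Drawing trees}

Edges of $\T_h''$ may be much longer than $h$. We replace trees made of them by trees that are quasiconvex at small scales. Below, $O(\delta)$ denotes a bound $C\delta$ with $C$ independent of $\ep$.

\begin{lemma}\label{draw}
Let $\ep$ be small, let $h$ be large in terms of $\ep$, and put $\delta=\lceil\ep h\rceil$. For each tree $T$ made of edges of $\T_h''$ there is a tree $\bar T$ in $\T$ that is a union of subtrees $\bar e$, one for each edge $e$ of $T$, with these properties.
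\begin{itemize}
\item[(a)] Each $\bar e$ lies within $2\delta$ of $e$ and has length at most $C(\ep)h$. Each vertex of $T$ is within $2\delta$ of $\bar T$.
\item[(b)] The union of the $\bar e$ over the edges at any vertex of $T$ is connected.
\item[(c)] Vertices of $\bar T$ at distance $r\leq c(\ep)h$ are joined in $\bar T$ by a path of length at most $C(\ep)r$.
\end{itemize}
\end{lemma}

\begin{proof}
Start from a vertex of $\T$ nearest to a root of $T$, and treat the edges $e=[p,q]$ in order away from the root. Follow $e$ by an edge path at bounded distance from it. While the end of this path is farther than $\delta$ from the current tree, take the last vertex of the path at distance $\delta$ from the tree, and add a shortest segment from it to the tree.

The chosen vertices are $\delta$-separated, which gives (a). The first segment added for $e$ ends at the root or on some $\bar e'$ with $p\in e'$, since disjoint edges are $ch$-separated. By the choice of last vertices, every further segment ends on the preceding one. This gives (b).

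For (c), let $x,y$ lie on different segments, with $x$ on the later one, which is attached at $x'$. As that segment is a shortest path to the earlier tree, $\dist(x,x')\leq\dist(x,y)$. So $\dist(x',y)\leq2\dist(x,y)$. Replace $x$ by $x'$ and repeat. At most $n_0=C(\ep)$ segments meet a ball of radius $h$. If $r\leq2^{-n_0-3}h$, the process therefore ends within $n_0$ steps, and gives a path of length at most $2^{n_0+1}r$.
\end{proof}

\section{Local uniformization}

Theorem \ref{main} is the case $N=\infty$ of the following result. The case $N=2$ contains Theorem \ref{wildrick}.

\begin{theorem}\label{existence}
In the setting of Theorem \ref{wildrick}, there are $A$ and $\eta$, depending only on $C_K$ and $\Lambda_K$, with the following property. For every $0<R\leq R_0/A$ and $2\leq N\leq\infty$ there are a neighborhood $\Omega$ of $z$ and a homeomorphism $f\colon\Omega\to\disk$ such that
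\begin{itemize}
\item[(i)] $B(z,R/A)\subset\Omega\subset B(z,AR)$;
\item[(ii)] for distinct $x,y\in\Omega$ with $t=d(x,y)/R\geq1/N$,
$$\frac{t}{A\log^{10}(2+1/t)}\leq|f(x)-f(y)|\leq A\,t\log^{10}(2+1/t);$$
\item[(iii)] if $N<\infty$, then $f$ is quasisymmetric with distortion function $(\log N)^{20}\eta$.
\end{itemize}
\end{theorem}

\subsection{Configurations}

In this subsection and the next we use constants
$$W\ll W_1\ll W_2\ll M\ll P\ll1/a.$$
Each is large in terms of the data and its predecessors. The constants $c,C$ do not depend on them, and neither does the small constant $c_0$ fixed in Step 3 below. We always assume $h\geq P$.

\begin{definition}
An \emph{$h$-configuration} consists of a function $u$ on the vertices of $\Delta$, a subgraph $\Gamma\subset S\subset\Delta$ and a forest $\Phi\subset S$ satisfying the four conditions below. Edges of $\Phi$ are called \emph{flat}, and the other edges of $S$ are \emph{steep}. A \emph{run} is a maximal path of flat edges in a side of a face of $S$.
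\begin{itemize}
\item[(C1)] $u$ is bipolar on $S$.
\item[(C2)] All increments are at most $P$. They are at most $2$ outside $S$, at least $1/2$ on steep edges, and equal to $a$ on flat edges.
\item[(C3)] Vertices of $\Phi$ at distance $r\leq c_0h$ are joined in $\Phi$ by a path of length at most $r/c_0$.
\item[(C4)] Every point of $\Delta$ is within $W_2h$ of $S$, and every run has length at most $W_2h$.
\end{itemize}
\end{definition}

There is a configuration with $h=\diam Y$. Define $u$ linearly on the two arcs of $\Gamma$, with increments in $[1,2]$. By Lemma \ref{cycle} it has a $C$-Lipschitz extension. Choose the extension by Lemma \ref{lex}, let $S$ consist of all edges of increment at least $1$, and let $\Phi$ be empty.

\begin{lemma}\label{face}
Assume (C1)--(C3), and let $F$ be a face of $S$.
\begin{itemize}
\item[(a)] On a curve of length $l$ in $\bar F$, the function $u$ varies by at most $Cl+2P$.
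\item[(b)] For an interval $I$, the edges of a side of $F$ that carry a value in $I$ form a path. This path has at most $2|I|+2$ steep edges and meets at most $1+2|I|/(c_0h)$ runs.
\end{itemize}
\end{lemma}

\begin{proof}
A triangle of $F$ with two edges outside $S$ has increments at most $4$. So does a triangle with exactly two edges in $S$, unless they meet at the top or bottom of $F$. Thus $u$ has bounded gradient on all but at most two triangles of $F$, which gives (a).

Suppose that two runs of a side are separated by $j\leq c_0h$ steep edges. The values at the ends of this steep path differ by at least $j/2$. By (C3) they differ by at most $aj/c_0$, a contradiction. This gives (b).
\end{proof}

\subsection{Refinement of configurations}

\begin{proposition}\label{refine}
If there is an $H$-configuration and $h=H/M\geq P$, then there is an $h$-configuration.
\end{proposition}

\begin{proof}
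Let $(u,S,\Phi)$ be the given configuration.

\medskip\noindent\textit{Step 1: Lakes.}
Call a triangle of $\T_h$ \emph{deep} if it lies in $\Delta$ at distance at least $h$ from $S$. By straightening and Lemma \ref{face}(a), $u$ varies by at most $Ch$ on a deep triangle. A \emph{lake} is a maximal union of deep triangles connected through edges. Its boundary edges are \emph{shore edges}, and the \emph{value} of a shore edge is the value of $u$ at its midpoint.

From a shore edge one can pass through the adjacent non-deep triangle to a point at distance less than $h$ from $S$, and then follow a shortest path to $S$. We call this an \emph{exit route}. It avoids the interiors of all deep triangles. As $S$ is connected, the interior of a lake is therefore simply connected. Its shore edges form one closed walk, in which consecutive edges are joined by a fan of triangles of the lake.

Call a lake \emph{large} if it contains a point at distance at least $W_1h$ from $S$. We claim that the shore values of a large lake do not lie in an interval of length $2Wh$.

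Suppose that they do, and let $F$ be the face containing the lake. Each shore edge is joined to $\partial F$ by a curve in $\bar F$ of length at most $Ch$. Apply Lemma \ref{face} at scale $H$, recalling that $M\gg W$. The shore lies within $Ch$ of two paths in $\partial F$, each with at most $CWh$ steep edges and at most one run. Each path is thus either within $CWh$ of $\Phi$ or of length at most $CWh$. Since the shore is connected, it either lies within $CWh$ of $\Phi$ or has diameter at most $CWh$.

In the first case, project the vertices of the shore to nearest vertices of $\Phi$, and join consecutive ones using (C3). This gives a homotopy, with tracks of diameter at most $CWh$, from the shore to a loop in the forest $\Phi$. So in both cases the shore is null-homotopic within $CWh$ of $S$. But it winds around a point at distance at least $W_1h$ from $S$. This proves the claim.

\medskip\noindent\textit{Step 2: Pieces and levels.}
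Fix a large lake in a face $F$. By (C4) and Lemma \ref{face}, at most $C(M)$ of its shore edges have values within $Wh$ of any given number. Consecutive values differ by at most $Ch$. By the claim, from any shore edge we therefore reach, in at most $C(M)$ steps, one whose value differs from the first by between $Wh$ and $2Wh$. Also by (C4), each triangle of the lake is joined to the shore by a chain of at most $C(M)$ triangles of the lake.

So every triangle of the lake belongs to an edge-connected set of at most $C(M)$ triangles that has two such shore edges. Take a maximal family of such sets with no triangle in common. Assign each triangle of the lake to a nearest member of the family in the dual graph of the lake, breaking ties by a fixed order. This partitions the lake into edge-connected \emph{pieces} of at most $C(M)$ triangles. Each piece has shore edges $e_-,e_+$ with values $t_-,t_+$ satisfying $Wh\leq t_+-t_-\leq2Wh$.

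For each piece choose an \emph{inner level} and an \emph{outer level} in the middle third of $[t_-,t_+]$. We require them to differ by at least $Wh/100$ from each other and from all values on runs of $F$. We also require outer levels of pieces that share an edge to differ by at least $Wh/100$.

This is possible. At most two runs of $F$ take values in $[t_-,t_+]$, and on each of them $u$ varies by at most $aW_2H\leq h$. The adjacency graph of the pieces is planar, so they can be ordered with at most five earlier neighbors each. Every choice then has to avoid at most eight intervals of length $3Wh/100$.

\medskip\noindent\textit{Step 3: Trees.}
Let $E$ be a piece. Its \emph{inner tree} is a spanning tree of its dual graph, drawn through barycenters and midpoints. Let $U$ be the union of the simplices of $\T_h''$ that lie in $E$ and miss $\partial E$. Thus $U$ is $E$ with a collar removed, and $\partial U$ is a union of circles. Let $G$ consist of $\partial U$ and the parts in $U$ of those edges of $\T_h$ that the inner tree does not cross. The set $U\setminus G$ is made of disks glued along arcs in the pattern of a tree. So it is an open disk, and its boundary $G$ is connected.

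The segment from the midpoint of $e_\pm$ to the adjacent barycenter in $E$ crosses $G$ at one vertex, which lies on $\partial U$. Delete these two vertices and their edges from $G$. Each deletion opens a circle. So what remains has one or two components, and each component has a loose end at both gaps. Spanning trees of these components are the \emph{outer trees} of $E$. Give each tree $T$ the corresponding inner or outer level $t_T$.

We need two kinds of auxiliary curves.
\begin{itemize}
\item Each tree has two \emph{ladders}, one of each sign. The ladder runs straight to the midpoint of $e_\pm$, from the adjacent barycenter or from a loose end, and then follows an exit route to $S$.
\item Each edge $e$ of a tree $T$ has a \emph{probe}. This is an arc that crosses $e$ at its midpoint and continues on both sides as follows. From an inner tree it goes, within the same triangle of $\T_h$, to a vertex of an outer tree. From an outer tree, on a side facing $U\setminus G$, it goes to the barycenter of that triangle. On a side facing the collar, it goes through the collar to a nearby edge of $\partial E$. It then follows an exit route if this is a shore edge. Otherwise it crosses the collar of the neighboring piece, to a vertex of an outer tree there.
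\end{itemize}
Thus each end of a probe of $T$ lies on $S$, or on a tree whose level differs from $t_T$ by at least $Wh/100$.

The trees of all large lakes are disjoint subcomplexes of $\T_h''$. They are $ch$-separated from each other and from $S$. As there are only boundedly many local patterns, the curves can be chosen to consist of boundedly many Euclidean segments, and possibly a final shortest path, with the following separation. A ladder stays $ch$ away from all trees but its own. A probe meets $T$ only at the midpoint of $e$. It stays $ch$ away from the edges of $T$ disjoint from $e$, and from all other trees except those on which it ends.

Fix $\ep$ small in terms of these separations, and draw the trees by Lemma \ref{draw}. From now on constants may depend on $\ep$. Fix $c_0$ so that (C3) holds for each $\bar T$, and so that the drawn trees are more than $c_0h$ from each other and from $S$.

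Straighten each probe $\tau$ to a curve $\bar\tau$ of length at most $Ch$, within $O(\delta)$ of $\tau$, that ends at vertices of $S$ or of the appropriate drawn trees. Perturb it so that elsewhere it misses vertices and crosses edges transversally.

Straighten each ladder to an edge path, and stop it at its first vertex in $S$. Replace the part before its last vertex at distance $\delta$ from $\bar T$ by a shortest path from $\bar T$, and erase loops. We obtain a path $x_0,\dots,x_l$ from $\bar T$ to $S$ with $l\leq Ch$. On it $|u-t_\pm|\leq Ch$, by Lemma \ref{face}(a). Since $W$ is large,
\begin{equation}\label{ladder}
\dist(x_i,\bar T)\geq ci\quad\text{and}\quad\pm(u(x_i)-t_T)\geq i.
\end{equation}

\medskip\noindent\textit{Step 4: The new function.}
We seek $w$ with $w=u$ on $S$, $w=t_T$ on each $\bar T$, and $\pm(w(x_i)-t_T)\geq i$ on its ladders. These requirements are lower and upper bounds for $w-u$, of size at most $C(M)h$. They can be met by a $C(M)$-Lipschitz function provided that a lower bound at $x$ never exceeds an upper bound at $y$ by more than $C(M)\dist(x,y)$. Indeed, one then takes the maximum of the cones over the lower bounds.

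Only pairs at distance less than $ch$ need to be checked. The lower bounds coming from $S$ and from ladders are nonpositive, and the upper bounds are nonnegative, by \eqref{ladder}. In the remaining case one point is on some $\bar T$, and the other is on $\bar T$ or one of its ladders. A shortest path between them misses $S$, so $|u(x)-u(y)|\leq2\dist(x,y)$. The first part of \eqref{ladder} then gives the required bound.

Choose $w$ by Lemma \ref{lex}. Its increments outside $S$ are at most $C(M)\leq P-1$. Add to $S$, as steep edges, all those of increment at least $1$. Because of the ladders, at least one new steep edge ascends from each $\bar T$, and at least one descends from it.

Let $T'$ be the smallest subtree of $\bar T$ containing all its vertices that meet steep edges. Choose positive inflows through the descending edges and positive outflows through the ascending edges, with equal totals. For a generic choice, the resulting flow is nonzero on every edge of $T'$. Orient $T'$ by this flow. Then every vertex of $T'$ has an incoming and an outgoing edge, counting the steep ones.

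Define $\chi$ on $T'$ to vanish at one vertex and to increase by $a$ along each oriented edge. Put $\chi=0$ on the old graph $S$. Each tree has length at most $C(M)h$. So $|\chi|\leq aC(M)h$, and $\chi$ is $aC(M)$-Lipschitz by Lemma \ref{draw}(c) and the separation of the trees. As $a$ is small, $\chi$ extends to all vertices with $|\chi|\leq h$ and increments at most $1/2$.

Let $u'=w+\chi$. Let $\Phi'$ be the union of $\Phi$ and the trees $T'$, and let $S'$ be the union of $S$, $\Phi'$ and the new steep edges. Conditions (C1)--(C3) hold at scale $h$ by construction. In particular Lemma \ref{face} applies to $(u',S',\Phi')$.

\medskip\noindent\textit{Step 5: Verification of (C4).}
A point of a large lake is within $Ch$ of two drawn trees whose levels differ by at least $Wh/100$. By Lemma \ref{face}(a), a shortest path between nearby points of these trees must meet $S'$. Every other point of $\Delta$ is within $W_1h$ of $S$. Hence
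\begin{equation}\label{depth}
\dist(x,S')\leq W_1h\quad\text{for all }x\in\Delta.
\end{equation}

Let $J$ be a run of a face $F'$ of $S'$, and let $F$ be the old face containing $F'$. Then $J$ lies either in one new tree or in a run of $F$. In both cases $u'$ varies by at most $2h$ on $J$.

For $\lambda\geq1$, call $y\in J$ \emph{$\lambda$-exposed} if there is an edge $e'$ of $\partial F'$, not in $J$, that lies within $\lambda h$ of $y$, carries a value within $\lambda h$ of $u'(y)$, and satisfies one of three conditions: it is steep; it lies in a run of length at most $\lambda h$; or it is joined to $y$ in $\Phi'$ by a path of length at most $\lambda h$. By Lemma \ref{face}(b), the possible edges $e'$ lie in at most $C\lambda$ runs and at most $C\lambda$ steep paths of length at most $C\lambda h$. As $\Phi'$ is a forest, all paths in it from $J$ to a given other run pass through one point of $J$. Therefore
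\begin{equation}\label{exposed}
\text{the $\lambda$-exposed points are covered by $C\lambda$ balls of radius $C\lambda h$.}
\end{equation}

\smallskip\noindent\textit{Case 1: $J$ lies in a new tree $\bar T$.}
Let the ends of $J$ lie in $\bar e_1$ and $\bar e_2$. Let $e$ be an edge of $T$ between $e_1$ and $e_2$ and disjoint from both, and let $\tau$ be its probe. The path $J$ is homotopic, with tracks of diameter $O(\delta)$, to a path in $T$ from $e_1$ to $e_2$. That path has odd intersection number with $\tau$. During this homotopy and the one from $\tau$ to $\bar\tau$, the ends of each curve avoid the other curve. So $\bar\tau$ crosses $J$ an odd number of times.

Each crossing is an end of exactly one maximal subarc of $\bar\tau$ in the Jordan domain $F'$. Hence some such subarc has exactly one end $y$ on $J$. At its other end $|u'-t_T|\leq Ch$, by Lemma \ref{face}(a). By the choice of levels, that end lies neither on a tree at which the probe ends nor on a run of $F$. So it lies on an edge of $\partial F'$, not in $J$, which is steep or belongs to $\bar T$. In the latter case, the separation of the probe and Lemma \ref{draw}(a),(b) show that this edge is joined to $y$ in $T'$ by a path of length at most $Ch$.

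Thus there is a $C$-exposed point within $Ch$ of $e$. By \eqref{exposed} there are at most $C$ such edges $e$. Lemma \ref{draw} now gives $\lng J\leq Ch$.

\smallskip\noindent\textit{Case 2: $J\subset\Phi$.}
A point $y\in J$ divides $\partial F'$ into three arcs: the two parts of $J$, and the rest. By \eqref{depth}, the closed $W_1h$-neighborhoods of these arcs, in the path metric of $\bar F'$, cover $\bar F'$. By Sperner's lemma they have a common point. So there are points $y_1,y_2,y_3$ on the three arcs that are joined in $\bar F'$ by curves of length at most $2W_1h$.

By (C3) at scale $H$, the part of $J$ between $y_1$ and $y_2$ has length at most $CW_1h$, and it contains $y$. Hence $y_3$ is within $CW_1h$ of $y$, both in position and in value. Its edge is steep, or lies in a new run, which is short by Case 1, or lies in $\Phi$, where (C3) applies again. So every $y\in J$ is $CW_1$-exposed. By \eqref{exposed} and (C3) at scale $H$, we get $\lng J\leq CW_1^2h\leq W_2h$.
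\end{proof}

\subsection{The first coordinate}

The constants above are now fixed, and $c,C$ may depend on them.

\begin{theorem}\label{first}
There is a function $u_0$, bipolar on the whole graph of $\Delta$, all of whose increments lie in $[2,C]$.
\end{theorem}

\begin{proof}
Apply Proposition \ref{refine} until $h<MP$. Every vertex $x\notin S$ is then joined to $S$ by a path of bounded length. The triangles of $\Delta$ that meet this path form a $2$-connected graph of bounded size, which contains at least two vertices of $S$. By Menger's theorem, $x$ lies on an \emph{ear}: a simple path, of length at most some $L\leq C$, that meets $S$ exactly in its two distinct ends. This remains true as $S$ grows.

Color the vertices with $1,\dots,m$, where $m\leq C$, so that distinct vertices within distance $10L$ have different colors. Suppose that the increments on $S$ are at least $\beta$. Move each value by at most $\beta/4$, so that a vertex of color $j$ has its value in $\frac{\beta}{4m}(j+m\mathbb Z)$. The function stays bipolar on $S$, and distinct vertices within distance $10L$ now differ in value by at least $\beta/4m$.

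Add an ear through each vertex of color $1$ outside $S$, and redefine $u$ linearly along it. These ears are disjoint. The function is bipolar on the enlarged graph, with increments at least $\beta/4mL$ there, and all increments remain bounded. Repeat the rounding and insertion for each color, and round once more. Now every edge has increment at least $c$. Multiply by a constant.
\end{proof}

\subsection{Equidistribution of area}

Let $u$ be any function such that $u-u_0$ has increments at most $1$. It orients the edges as $u_0$ does, and its increments lie in $[1,C]$. By Section \ref{bip} it has no critical points other than $p_\pm$. So its level sets, which we call \emph{leaves}, are arcs from the left arc of $\Gamma$ to the right arc.

A \emph{transversal} is a curve from $p_-$ to $p_+$ along which $u$ increases at rate at least $1$. Increasing edge paths are transversals for all such $u$ at once. Every point lies on a transversal, as one sees by joining it to the highest and lowest vertices of its triangle.

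For transversals $\gamma,\gamma'$, let $G(\gamma,\gamma')$ be the closed set of points to the right of $\gamma$ and to the left of $\gamma'$. If $\gamma$ is strictly to the left of $\gamma'$ over an interval $I$, we call $B=G(\gamma,\gamma')\cap u^{-1}(I)$ a \emph{box over $I$}. Its \emph{mass} is $m(B)=\area(B)/|I|$. We consider only boxes in $B(z,c_1N)$ with $|I|\leq cN$.

\begin{lemma}\label{box}
Let $|I|=s\leq\alpha$, and let $\sigma$ be a curve in $u^{-1}(I)$ joining transversals $\gamma$ and $\gamma'$. Put $G_\alpha=\{x\in G(\gamma,\gamma'):\dist(u(x),I)\leq\alpha\}$.
\begin{itemize}
\item[(a)] $G_\alpha$ lies within $C\alpha$ of $\sigma$.
\item[(b)] If $\gamma,\gamma'$ bound a box $B$ over $I$ of mass $m$, then $G_\alpha$ is covered by $C(1+m/\alpha)$ balls of radius $C\alpha$. Moreover, $\diam B\leq C(m+s)$ and $m\leq C(\lng\sigma+s)$.
\end{itemize}
\end{lemma}

\begin{proof}
Follow a transversal through $x\in G_\alpha$ over the $\alpha$-neighborhood of $I$. If it meets $\gamma$ or $\gamma'$, continue along that curve to an end of $\sigma$. Otherwise it separates $\gamma$ from $\gamma'$ in $u^{-1}(I)$, and so it meets $\sigma$. This proves (a), and hence the last inequality in (b).

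If $x\in B$ is farther than $Cs$ from the two bounding arcs of $\gamma$ and $\gamma'$, follow a transversal from $x$ to the middle level of $I$. The ball of radius $cs$ about the point reached lies in $B$. Comparing areas, we see that $B$ is covered by $C(1+m/s)$ balls of radius $Cs$. Since $B$ is connected, it is then covered by $C(1+m/\alpha)$ balls of radius $C\alpha$, and has the stated diameter. Now apply (a) to a leaf of $B$.
\end{proof}

Let $k_0$ be a large constant. For $k_0\leq k\leq n$ put
$$s_k=2^{-k}N,\qquad\theta_k=k^{-8/7},\qquad L_k=k\theta_k^{-7}s_k=k^9s_k.$$
Choose an increasing edge path from $p_-$ to $p_+$ through each point of a maximal $s_k$-separated set of vertices of $\Delta$. Let $\mathcal G_k$ consist of the paths chosen for all indices up to $k$. It has at most $C4^k$ members.

\begin{proposition}\label{equi}
The function $u$ can be chosen with the following property. Let $B$ be a box over an interval of length $s_k$, bounded by members of $\mathcal G_k$, with $m(B)\geq L_k$. Then the parts of $B$ over the two halves of the interval have masses $(1+O(\theta_k))m(B)$. The implied constant does not depend on $k_0$.
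\end{proposition}

\begin{proof}
Put $\alpha_k=s_k/\theta_k$ and $r_k=s_k/\theta_k^2$. For the points $x_i$ of a maximal $r_k$-separated set of vertices, let $\varphi_{k,i}$ interpolate the vertex values of $(2-\dist(\cdot,x_i)/r_k)_+$. The supports have bounded overlap and area at most $Cr_k^2$. At each point some $\varphi_{k,i}$ is at least $1/2$. Let the variables $X_{k,i}$ be independent with density $(1-|t|)_+$, and set
$$\xi_k=\alpha_k\sum_iX_{k,i}\varphi_{k,i},\qquad u=u_0+\sum_{k=k_0}^n\xi_k.$$
Then $|\xi_k|\leq C\alpha_k$, and $\xi_k$ has increments at most $C\theta_k$. For large $k_0$, the increments of $u-u_0$ are at most $1$.

Fix $k$ and drop it from the notation. Fix $G=G(\gamma,\gamma')$ with $\gamma,\gamma'\in\mathcal G_k$; this set is not random. Fix also intervals $I_1,I_2$ of equal length, with ends in $\theta s\mathbb Z$, that lie in a common interval of length $3s$ within $CN$ of $u_0(z)$. There are at most $C64^k$ such choices. Let
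$$Z=\area(G\cap u^{-1}I_1)-\area(G\cap u^{-1}I_2).$$
Condition on $w=u-\xi_k$. Only points of $G^*=\{x\in G:\dist(w(x),I_1)\leq C\alpha\}$ can contribute to $Z$. Put $\mu=\area G^*$.

The density of $\xi_k(x)$ is $C\alpha^{-2}$-Lipschitz. So the conditional mean of $Z$ is at most $C\theta^2\mu$ in absolute value. Changing one $X_{k,i}$ changes $Z$ by at most twice the area of the part of $G^*$ in the support of $\varphi_{k,i}$. The squares of these bounds sum to at most $Cr^2\mu$. By the bounded differences inequality \cite{McD}, the probability that $Z$ deviates from its conditional mean by more than $\lambda r\sqrt{k\mu}$ is at most $2e^{-c\lambda^2k}$. Take $\lambda$ to be a large constant and sum over all $k$ and all choices. We find an outcome for which always
$$|Z|\leq C\theta^2\mu+Cr\sqrt{k\mu}.$$

Now let $B$ be as in the statement, over $I$ and of mass $m$, and let $I_1,I_2$ lie in the concentric interval $3I$. Lemma \ref{box}(b) gives $\mu\leq C\alpha m$. Hence
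$$|Z|\leq C\theta sm\bigl(1+\sqrt{L_k/m}\bigr)\leq C\theta\area(B).$$
Some interval of the grid $\theta s\mathbb Z$ inside $I$ carries area at most $C\theta\area(B)$. By the last estimate, so does every grid interval that meets $I$. The halves of $I$ differ from a pair $I_1,I_2$ by boundedly many grid intervals, and the result follows.
\end{proof}

\subsection{The second coordinate}

Fix $u$ as in Proposition \ref{equi}, and write $\Lambda(r)=\log^{10}(2+N/(1+r))$.

\begin{proposition}\label{second}
There is a function $v$ on a ball $B(z,cN)$ such that $F=(u,v)$ satisfies
\begin{equation}\label{bilip}
c\,r/\Lambda(r)\leq|F(x)-F(y)|\leq C\,r\Lambda(r),\qquad r=d_N(x,y).
\end{equation}
\end{proposition}

\begin{proof}
We first show that a box over an interval of length $s_k$, with mass at least $3L_k$, can be cut by a member of $\mathcal G_k$ into two boxes of mass at least $L_k$. Move across the box along a leaf in steps of at most $s_k$, and at each step choose a member of $\mathcal G_k$ passing within $Cs_k$. By Lemma \ref{box}(a), the area of the box to its left starts at $O(s_k^2)$, changes by $O(s_k^2)$ at each step, and ends within $O(s_k^2)$ of the total. So some member bisects the area up to $O(s_k^2)$. It cannot meet a bounding transversal over the interval, since one part would then have area $O(s_k^2)$.

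Follow the leaf through $z$ in both directions until it reaches distance $c_1N/2$ from $z$. Choose members of $\mathcal G_{k_0}$ passing within $Cs_{k_0}$ of the two ends. If $k_0$ is large, Lemma \ref{box} shows that they bound a box $B_0\subset B(z,c_1N)$ over the interval $I_0$ of length $4s_{k_0}$ centered at $u(z)$. This box contains $z$, and its part over any subinterval of length $s_{k_0}$ has mass at least $cN\geq L_{k_0}$. We now fix $k_0$ and let constants depend on it. These masses are then comparable to $N$, and $B_0$ contains a ball $B(z,cN)$.

For $\omega\in[0,s_{k_0})$, call the intervals $\omega+s_k[j,j+1]$, $j\in\mathbb Z$, the intervals of generation $k$. To the part of $B_0$ over each interval of generation $k_0$ in $I_0$, assign the \emph{target} $[0,N]$. Then proceed inductively. In generation $k$, cut the boxes until all masses lie in $[L_k,3L_k]$. At each cut, divide the target from left to right in proportion to the masses. If $k<n$, split each box into its parts over the two halves of its interval, and give both parts the target of the whole.

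By Proposition \ref{equi}, these parts have mass at least $L_{k+1}$, and the ratio of target length to mass changes by a factor $1+O(\theta_k)$. Since $\sum\theta_k<\infty$, every target in generation $k$ has length comparable to $L_k$.

In generation $n$ we have $s_n=1$. By Lemma \ref{box}(b), each box meets at most $CL_n$ triangles, and each of its leaves has length comparable to $L_n$. Let $v_\omega$ map each of these leaves onto the target of the box, linearly in arclength. Then
\begin{equation}\label{speed}
v_\omega\text{ increases along every leaf at a rate comparable to }1.
\end{equation}
The length of a leaf within one triangle is a $C$-Lipschitz function of the level. Summing over the triangles of a box shows that $v_\omega$ is continuous, with gradient at most $CL_n$, over each interval of generation $n$.

Always cutting with the first suitable member of $\mathcal G_k$, in a fixed order, makes $v_\omega(x)$ measurable in $\omega$. Let $v$ be the average of $v_\omega$ over $\omega$. It is defined on the part of $B_0$ over the middle half of $I_0$, and it satisfies \eqref{speed}.

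Let $x,y\in B(z,cN)$ be joined by a geodesic of length $r$. Its image under $u$ is an interval of length at most $Cr$. This interval contains a division point of generation $k$ with probability at most $Cr/s_k$. If it contains none, then by Lemma \ref{box}(b) the geodesic crosses at most $Cr/L_k$ boxes of that generation completely. In that case $|v_\omega(x)-v_\omega(y)|\leq C(L_k+r)$, and for $k=n$ we also have the bound $CL_nr$.

Choose $j\in[k_0,n]$ with $s_j\asymp1+r$, taking $j=n$ if $r\leq1$. Summing according to the first generation in which a division point occurs gives
\begin{equation}\label{upper}
|v(x)-v(y)|\leq Cr\sum_{k=k_0}^j\frac{L_k}{s_k}\leq Crj^{10}\leq Cr\Lambda(r).
\end{equation}
As $u$ is Lipschitz, this proves the upper bound in \eqref{bilip}.

For the lower bound, shrink the ball, and put $\tau=|u(x)-u(y)|$. A transversal joins $y$ to a point $y'$ on the leaf of $x$, with $d_N(y,y')\leq\tau$. By \eqref{speed}, $d_N(x,y')\leq C|v(x)-v(y')|$. The function $t\Lambda(t)$ is increasing up to a constant factor. So \eqref{upper}, applied to $y$ and $y'$, yields
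\begin{equation}\label{lower}
r\leq C|v(x)-v(y)|+C\tau\Lambda(\tau).
\end{equation}
Thus $r\leq CD\Lambda(D)$, where $D=|F(x)-F(y)|$. If $q=r/D>1$, this gives $q\leq C\Lambda(r)+C\log^{10}q$, and hence $q\leq C\Lambda(r)$.
\end{proof}

\subsection{The proof of Theorem \ref{existence}}\label{end}

\begin{proof}[Proof of Theorem \ref{existence}]
For finite $N$, we may increase $N$ by a bounded factor and assume that it is a large power of $2$. Let $g_N=(F-F(z))/N$, with $F$ from Proposition \ref{second}. By \eqref{model}, it is defined on a closed $\rho$-ball $B$ about $z$ of fixed radius $c$. When $t=\rho(x,y)\geq1/N$ we have $d_N(x,y)\asymp Nt$. So \eqref{bilip} gives the estimate in (ii) for $g_N$. When $t<1/N$ it gives $|g_N(x)-g_N(y)|\leq CN^{-1}\log^{10}N$.

The map $F$ is $C\log^{10}N$-bi-Lipschitz for $d_N$, and $d_N$ is uniformly quasisymmetric to $\rho$. Hence $g_N$ satisfies (iii). By the Arzel\`a--Ascoli argument, a subsequence of the $g_N$ converges uniformly on $B$. The limit $g_\infty$ satisfies the estimate in (ii) for all pairs.

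In every case, $g_N$ is a continuous injection of $B$ with $g_N(z)=0$, and $|g_N|\geq c_2$ on the bounding sphere of $B$, where $c_2\asymp1$. By invariance of domain, its image contains the open disk of radius $c_2$ about $0$. Let $\Omega$ be the preimage of that disk, and put $f=g_N/c_2$. The upper estimates show that $\Omega$ contains a $\rho$-ball of radius $c$ about $z$. This gives (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{distortion}(i)]
By \eqref{upper}, the map $(u,v/\log^{10}N)$ is $C$-Lipschitz for $d_N$. By \eqref{lower}, it contracts distances by a factor of at most $C\log^{10}N$. Apply \eqref{model}, after replacing $R$ and $N$ by bounded multiples.
\end{proof}

\end{document}
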